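\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\DD}{\mathbb D}
\newcommand{\TT}{\mathbb S^1}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\bS}{\mathbf S}
\newcommand{\bU}{\mathbf U}
\newcommand{\bW}{\mathbf W}
\newcommand{\HH}{\mathcal H}
\DeclareMathOperator{\LIL}{LIL}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator*{\esssup}{ess\,sup}

\begin{document}
\title{The sharp form of Makarov's theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We characterise the gauge functions $h$ for which the harmonic measure of every simply connected plane domain is absolutely continuous with respect to the Hausdorff measure $\HH^h$. The answer is an integral test, valid without regularity assumptions on $h$. It contains one constant, the maximal asymptotic variance $\Sigma_*^2$ of $\log f'$ over conformal maps $f$. When the test fails, one Jordan domain, the same for every $h$, has singular harmonic measure.

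We show that $\Sigma_*$ is the best constant in Makarov's law of the iterated logarithm, that it gives the asymptotics of the universal integral means spectrum at the origin, and that it is approximated by polynomial Julia sets. This answers a question of Ivrii. The main step is to glue arbitrary conformal maps with a bounded loss of variance.
\end{abstract}

\maketitle

\section{Introduction}

In 1985, Makarov \cite{M85} compared the harmonic measure $\omega$ of a simply connected domain $\Omega\subsetneq\C$ with the Hausdorff measures given by the gauges
\begin{equation}\label{eq:makarov}
h(r)=r\exp\Bigl(C\sqrt{\log\tfrac1r\,\log_3\tfrac1r}\,\Bigr),
\end{equation}
where $\log_j$ is the $j$-fold iterated logarithm. If $C$ is large, then $\omega\ll\HH^h$ for every $\Omega$. If $C>0$ is small, there are domains with $\omega\perp\HH^h$. This leaves two questions: exactly which gauges work for all domains, and is there a worst domain?

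Let $\bS$ be the class of univalent functions in the unit disk $\DD$ with $f(0)=0$ and $f'(0)=1$, and let $m$ be normalised length on the unit circle $\TT$. Makarov's theorem rests on a uniform bound for the \emph{LIL constant}
\[
C_{\LIL}(f)=\esssup_{\zeta\in\TT}\ \limsup_{r\to1}
\frac{|\log f'(r\zeta)|}{\sqrt{\log\frac1{1-r}\,\log_3\frac1{1-r}}},\qquad f\in\bS .
\]
The growth of $\log f'$ is also measured by the \emph{asymptotic variance} and the \emph{integral means spectrum},
\begin{align*}
\sigma^2(\log f')&=\limsup_{r\to1}\frac1{|\log(1-r)|}\int_{\TT}|\log f'(r\zeta)|^2\,dm,\\
\beta_f(\tau)&=\limsup_{r\to1}\frac1{|\log(1-r)|}\log\int_{\TT}|f'(r\zeta)^\tau|\,dm,\qquad\tau\in\C .
\end{align*}
For Jordan curves invariant under a hyperbolic conformal dynamical system, one has $C_{\LIL}^2(f)=\sigma^2(\log f')=2\beta_f''(0)$, see \cite{PUZ,McM,AIPP}. For general domains these identities fail.

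Astala, Ivrii, Per\"al\"a and Prause \cite{AIPP} studied the corresponding universal bounds for infinitesimal deformations of the disk. They showed that the maximal asymptotic variance $\Sigma^2$ of the Beurling transform lies between $0.87913$ and $1$ and is approximated by nearly circular Julia sets. They also proved $\liminf_{\tau\to0}4B(\tau)/\tau^2\ge\Sigma^2$ for the universal spectrum $B(\tau)=\sup_{f\in\bS}\beta_f(\tau)$. Here we work with all conformal maps and with the constant
\[
\Sigma_*^2:=\sup_{f\in\bS}\sigma^2(\log f').
\]

Our main result answers both questions above. By a \emph{gauge} we mean any non-decreasing function $h\colon(0,\infty)\to(0,\infty)$ with $h(0+)=0$.

\begin{theorem}\label{thm:main}
There is a Jordan domain $\Omega_*$ with the following property. Given a gauge $h$, put
\[
g(s)=\inf_{0<r\le e^{-s}}\log^+\frac{h(r)}r,\qquad
J(h)=\int_1^\infty\Bigl(1+\frac{g(s)}{\sqrt s}\Bigr)\exp\Bigl(-\frac{g(s)^2}{\Sigma_*^2\,s}\Bigr)\frac{ds}s .
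\]

{\em (i)} If $J(h)<\infty$, then $\omega\ll\HH^h$ for every simply connected domain $\Omega\subsetneq\C$.

{\em (ii)} If $J(h)=\infty$, then the harmonic measure of $\Omega_*$ is carried by a set of zero $\HH^h$-measure.
\end{theorem}

Thus a gauge which works for $\Omega_*$ works for every simply connected domain. The gauge \eqref{eq:makarov} works for all domains if and only if $C>\Sigma_*$. At the critical constant, the gauge
\[
h(r)=r\exp\Bigl(\Sigma_*\sqrt{\log\tfrac1r\,\bigl(\log_3\tfrac1r+c\log_4\tfrac1r\bigr)}\,\Bigr)
\]
works for all domains if and only if $c>3/2$. For an individual conformal repeller, tests of this type were obtained by Przytycki, Urba\'nski and Zdunik \cite{PUZ} using thermodynamic formalism.

The closest earlier result on universal bounds is due to Ivrii, partly in joint work with Kayumov. For $0<k<1$, let $\bS_k\subset\bS$ consist of the maps with a $k$-quasiconformal extension, and let $B_k=\sup_{f\in\bS_k}\beta_f$. According to \cite[Theorem 1.2]{I},
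\begin{equation}\label{eq:ivrii}
\Sigma^2(k):=\sup_{f\in\bS_k}\sigma^2(\log f')=\sup_{f\in\bS_k}C_{\LIL}^2(f)=\lim_{\tau\to0}\frac{B_k(\tau)}{|\tau|^2/4}.
\end{equation}
The proof uses a local variance estimate, the box lemma, which is obtained by periodising Beltrami coefficients and needs $k<1$. Ivrii asked whether a variant holds for all conformal maps with the constant $\lim_{k\to1}\Sigma^2(k)$. The next theorem, together with the local estimate \eqref{eq:box} below, gives a positive answer.

\begin{theorem}\label{thm:principle}
We have
\[
\Sigma_*^2=\max_{f\in\bS}C_{\LIL}^2(f)=\lim_{\C\ni\tau\to0}\frac{B(\tau)}{|\tau|^2/4}=\lim_{k\to1}\Sigma^2(k).
\]
The Riemann map of $\Omega_*$ maximises both $\sigma^2(\log f')$ and $C_{\LIL}(f)$.
\end{theorem}

Both theorems depend on an estimate at a fixed radius, proved in Section \ref{sec:variance}:

\begin{theorem}\label{thm:variance}
Uniformly for $0\le r<1$,
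\[
\sup_{f\in\bS}\int_{\TT}|\log f'(r\zeta)|^2\,dm=\Sigma_*^2\log\frac1{1-r^2}+\mathcal O(1).
\]
\end{theorem}

To prove it, we glue conformal maps by composing their Koebe root transforms, as in the conformal snowflakes of Beliaev and Smirnov \cite{BS}. For integral means one may discard a fixed proportion of the boundary before gluing. For the variance this would change the leading term, so we keep the entire boundary and make room for the gluing by a square root.

In Section \ref{sec:fractal}, we extend the fractal approximation of \cite{AIPP} beyond the infinitesimal setting. The idea that Julia sets should be nearly extremal goes back to Carleson and Jones \cite{CJ}. See \cite{BSsurvey} for the work of Binder, Jones, Makarov and Smirnov on the corresponding problem for spectra.

\begin{theorem}\label{thm:julia}
For every large $d$ there is a hyperbolic polynomial of degree $d$, whose Julia set is a quasicircle, such that the Riemann map $\varphi$ of its basin of infinity satisfies
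\[
\sigma^2(\log\varphi')\ge\Sigma_*^2-C\,\frac{\log\log d}{\log d}.
\]
\end{theorem}

In Section \ref{sec:brownian} we compare $\log f'$ with a complex Brownian motion $\bW$, normalised by $\E|\bW(t)|^2=t$, and prove Theorem \ref{thm:principle}. This approach to Makarov's law is due to Lyons \cite{L}; see also \cite{M90,Isparse}. Theorem \ref{thm:main} is proved in Section \ref{sec:hausdorff}. Finally, in Section \ref{sec:limit} we solve the extremal problems for $\log f'$ on the scale of the central limit theorem:

\begin{theorem}\label{thm:limit}
For every bounded Lipschitz function $\Psi\colon\C\to\mathbb R$,
\[
\lim_{r\to1}\ \sup_{f\in\bS}\int_{\TT}\Psi\biggl(\frac{\log f'(r\zeta)}{\sqrt{|\log(1-r^2)|}}\biggr)dm=\sup_{T\le\Sigma_*^2}\E\,\Psi(\bW(T)),
\]
where $T$ ranges over stopping times. In particular, for $x>0$,
\[
\lim_{r\to1}\ \sup_{f\in\bS}\ m\Bigl\{\zeta:\log|f'(r\zeta)|>x\sqrt{|\log(1-r^2)|}\Bigr\}=\frac2{\sqrt\pi}\int_{x/\Sigma_*}^\infty e^{-u^2}du .
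\]
\end{theorem}

The last expression is twice the Gaussian tail. A central limit theorem for extremals of the infinitesimal problem was proved in \cite{I}.

We do not determine the numerical value of $\Sigma_*$. It is known that
\[
0.93<\Sigma_*^2<1 .
\]
The lower bound is from \cite[Section 8]{AIPP}, which improved on \cite{HK}. The upper bound is a recent theorem of Hedenmalm \cite{H}, based on the methods which settled Brennan's conjecture \cite{OAI,BIPS}. By Theorem \ref{thm:variance}, his uniform constant $\Sigma^2_{\max}$ equals $\Sigma_*^2$. Our proofs use only that $\Sigma_*>0$.

\section{Bloch functions and conformal maps}\label{sec:bloch}

In this section, we describe some operations which change the variance by a bounded amount. The letters $C,c$ denote positive constants, absolute unless they refer to a fixed function. We freely use Koebe's covering, growth and distortion theorems \cite{D}.

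\subsection{Taylor coefficients}
Put $\ell(z)=\log\frac1{1-|z|^2}$, and define $r_s\in[0,1)$ by $\ell(r_s)=s$. For $b(z)=\sum\hat b(k)z^k$, let
\[
V_b(s)=\int_{\TT}|b(r_s\zeta)-b(0)|^2dm,\qquad Q_N(b)=\sum_{1\le k<N}|\hat b(k)|^2 .
\]
Suppose that $\|b\|_{\mathcal B}=\sup(1-|z|^2)|b'(z)|\le C$. Parseval's formula for $b'$ on the circle $|z|=1-1/(2n)$ gives
\begin{equation}\label{eq:blocks}
\sum_{n\le k<2n}|\hat b(k)|^2\le C,\qquad\text{and hence}\qquad\sum_{k<N}\frac kN\,|\hat b(k)|^2\le C .
\end{equation}
Since $V_b(\log N)=\sum_{k\ge1}|\hat b(k)|^2(1-1/N)^k$, it follows that
\begin{equation}\label{eq:VQ}
V_b(\log N)=Q_N(b)+\mathcal O(1).
\end{equation}
Moreover $0\le V_b'(s)\le\|b\|^2_{\mathcal B}$, because $|b-b(0)|^2$ and $\|b\|_{\mathcal B}^2\,\ell-|b-b(0)|^2$ are subharmonic. As $\|\log f'\|_{\mathcal B}\le6$ for $f\in\bS$, the function
\[
V(s):=\sup_{f\in\bS}V_{\log f'}(s)
\]
is non-decreasing and $36$-Lipschitz.

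\begin{lemma}\label{lem:negligible}
Let $f\in\bS$ and $a\in\C\setminus f(\DD)$, and let $u$ be either $\log(f/z)$ or $\log(1-f/a)$. If $\|b\|_{\mathcal B}\le C$ and $|\lambda|\le2$, then replacing $b$ by $b+\lambda u$ changes $V_b(s)$ and $Q_N(b)$ by $\mathcal O(1)$.
\end{lemma}

\begin{proof}
The image of $\{1/2<|z|<r\}$ under $f$ lies in $\{2/9<|w|<(1-r)^{-2}\}$. By univalence, the area integral of $|f'/f|^2$ over the first annulus is at most $C\log\frac1{1-r}$. The same bound follows for the Dirichlet integral of $u=\log(f/z)$ over $\{|z|<r\}$. Taking $r=1-1/(2n)$, we get
\[
\sum_{n\le k<2n}|\hat u(k)|^2\le C\,\frac{\log 2n}n .
\]
This also holds for $u=\log(1-f/a)=\log(f/z)-\log(f_a/z)$, since $f_a=f/(1-f/a)\in\bS$. By \eqref{eq:blocks} and the Cauchy--Schwarz inequality on dyadic blocks, $\sum_{k\ge1}\bigl(|\hat b(k)\hat u(k)|+|\hat u(k)|^2\bigr)\le C$.
\end{proof}

For a univalent function with $f(0)=0$, we set
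\[
L_f(z)=\log\frac{zf'(z)}{f(z)},\qquad L_f(0)=0 .
\]
Then $\|L_f\|_{\mathcal B}\le C$ and $L_{f\circ\phi}=L_f\circ\phi+L_\phi$. By Lemma \ref{lem:negligible} and \eqref{eq:VQ},
\begin{equation}\label{eq:LV}
Q_N(L_f)=V_{\log f'}(\log N)+\mathcal O(1).
\end{equation}

\subsection{Changing the base point}
For $a\in\DD$, let $\gamma_a(z)=(z+a)/(1+\bar az)$.

\begin{lemma}\label{lem:sub}
Let $f\in\bS$ and $b=\log f'$. For all $a\in\DD$ and $s,t\ge0$,
\[
V_{b\circ\gamma_a}(t)\le V(t)+C,\qquad V_b(s+t)\le V_b(s)+V(t)+C .
\]
\end{lemma}

\begin{proof}
Up to a constant, $b\circ\gamma_a$ equals $\log(f\circ\gamma_a)'+2\log(1+\bar az)$. So the first inequality follows from Lemma \ref{lem:negligible}, applied to the identity map.

Let $\zeta,\eta$ be independent and uniform on $\TT$, and put $a=r_s\zeta$, $w=\gamma_a(r_t\eta)$. Given $a$, the mean of $b(w)$ is $b(a)$. Therefore
\[
\E|b(w)|^2=V_b(s)+\E\,V_{b\circ\gamma_a}(t)\le V_b(s)+V(t)+C .
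\]
The law of $w$ is rotation invariant, so the left side equals $\E\,V_b(\ell(w))$. Now $\ell(w)=s+t+2\log|1+\bar ar_t\eta|$, whence $\E|\ell(w)-s-t|\le C$. As $V_b$ is $36$-Lipschitz, the second inequality follows.
\end{proof}

\subsection{Bounded maps}
Let $\bU$ be the class of univalent maps $\phi\colon\DD\to\frac12\DD$ with $\phi(0)=0$ and $\phi'(0)\ge1/256$.

\begin{lemma}\label{lem:bounded}
For every $f\in\bS$ there is $\phi\in\bU$ with $\phi'(0)\ge1/128$ such that $|Q_N(L_\phi)-Q_N(L_f)|\le C$ for all $N$.
\end{lemma}

\begin{proof}
By the Schwarz lemma, $f$ omits a value $a$ with $|a|\le1$. The function $v=\sqrt{1-f/a}$, with $v(0)=1$, is univalent, and $v(z)+v(z')\ne0$ for all $z,z'\in\DD$. Hence $w=(v-1)/(v+1)$ is holomorphic and univalent, and $w(z)w(z')\ne1$. Since $w(0)=0$ and $|w'(0)|=1/(4|a|)\ge1/4$, the image of $w$ contains the disk $\frac1{16}\DD$. It follows that $|w|<16$. We let $\phi$ be the rotation of $w/32$ with $\phi'(0)>0$. Finally,
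\[
\frac{f'}f=\frac{2vv'}{v^2-1},\qquad\frac{w'}w=\frac{2v'}{v^2-1},
\]
so $L_f-L_\phi=\frac12\log(1-f/a)$, and Lemma \ref{lem:negligible} applies.
\end{proof}

\section{Maximal variance}\label{sec:variance}

In this section, we prove Theorem \ref{thm:variance} and construct $\Omega_*$.

\subsection{A gluing lemma}
For $\phi\in\bU$ and an integer $N\ge1$, the Koebe root transform is
\[
K_N\phi(z)=\phi(z^N)^{1/N}=z\,e^{u(z^N)/N},\qquad u=\log(\phi/z),\quad u(0)\in\mathbb R .
\]
It maps $\DD$ univalently into $\{|z|<2^{-1/N}\}$, and $L_{K_N\phi}(z)=L_\phi(z^N)$.

\begin{lemma}\label{lem:glue}
Let $f$ be univalent in $\DD$ with $f(0)=0$, let $\phi\in\bU$, and put $F=f\circ K_N\phi$. Then
\begin{equation}\label{eq:low}
\hat L_F(k)=\phi'(0)^{k/N}\hat L_f(k),\qquad k<N,
\end{equation}
and for every integer $M\ge1$,
\begin{equation}\label{eq:glue}
Q_{NM}(L_F)\ge Q_N(L_f)+Q_M(L_\phi)-C .
\end{equation}
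\end{lemma}

\begin{proof}
We have $L_F=p+q$, where $p=L_f\circ K_N\phi$ and $q(z)=L_\phi(z^N)$. Since $K_N\phi(z)=\phi'(0)^{1/N}z\,(1+\mathcal O(z^N))$, we get \eqref{eq:low}. As $\phi'(0)^{2k/N}\ge1-Ck/N$, \eqref{eq:blocks} gives $Q_N(L_F)\ge Q_N(L_f)-C$.

For the higher coefficients we use the conformal invariance of the Dirichlet integral:
\[
\pi\sum_kk\,|\hat p(k)|^2=\int_{K_N\phi(\DD)}|L_f'|^2\,dA\le\int_{|z|<2^{-1/N}}\frac{C\,dA}{(1-|z|)^2}\le CN .
\]
Thus on the block $2^jN\le k<2^{j+1}N$, the coefficients of $p$ have $\ell^2$-norm at most $C2^{-j/2}$. Those of $q$ have $\ell^2$-norm at most $C$, by \eqref{eq:blocks} for $L_\phi$. Hence $\sum_{k\ge N}|\hat p(k)\hat q(k)|\le C$, and
\[
\sum_{N\le k<NM}|\hat p(k)+\hat q(k)|^2\ge Q_M(L_\phi)-C .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:variance}]
By Lemmas \ref{lem:bounded} and \ref{lem:glue} and by \eqref{eq:LV}, we have $V(s+t)\ge V(s)+V(t)-C$ when $e^s$ and $e^t$ are integers. Since $V$ is Lipschitz, this holds for all $s,t\ge0$. Together with Lemma \ref{lem:sub},
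\[
|V(s+t)-V(s)-V(t)|\le C .
\]
It follows that $\lim_n2^{-n}V(2^ns)$ exists, differs from $V(s)$ by at most $C$, and is additive and Lipschitz in $s$. So $V(s)=\alpha s+\mathcal O(1)$ for some $\alpha$, and clearly $\Sigma_*^2\le\alpha$.

Choose $f_n\in\bS$ with $V_{\log f_n'}(n)\ge V(n)-1$. By Lemma \ref{lem:sub},
\[
V_{\log f_n'}(s)\ge V(n)-V(n-s)-C\ge\alpha s-C,\qquad0\le s\le n .
\]
A subsequential limit $f\in\bS$ satisfies $V_{\log f'}(s)\ge\alpha s-C$ for all $s$. Hence $\alpha=\Sigma_*^2$.
\end{proof}

Combining Theorem \ref{thm:variance} with Lemma \ref{lem:sub}, we obtain a box lemma for all conformal maps, with hyperbolic disks in place of boxes:
\begin{equation}\label{eq:box}
V_{(\log f')\circ\gamma_a}(t)\le\Sigma_*^2\,t+C,\qquad f\in\bS,\ a\in\DD,\ t\ge0 .
\end{equation}

Let $\phi$ be the map which Lemma \ref{lem:bounded} assigns to the limit $f$ in the last proof. Our building blocks will be its dilations
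\[
\phi_M(z)=\phi(e^{-1/M}z),\qquad M=2,3,\dots
\]
They belong to $\bU$, and by \eqref{eq:blocks} and \eqref{eq:LV},
\begin{equation}\label{eq:block}
Q_M(L_{\phi_M})\ge\Sigma_*^2\log M-C .
\end{equation}

\subsection{An extremal Jordan domain}
We call $f\in\bS$ \emph{extremal} if
\[
V_{\log f'}(s)\ge\Sigma_*^2\,s-\mathcal O(\sqrt s),\qquad s\to\infty .
\]

\begin{proposition}\label{prop:jordan}
There is an extremal map $f_*\in\bS$ such that $\Omega_*=f_*(\DD)$ is a Jordan domain.
\end{proposition}

\begin{proof}
Put $M_j=2^j$, $N_1=1$, $N_{j+1}=6M_jN_j$ and $\Phi_j=K_{N_j}\phi_{M_j}$. Each $\Phi_j$ is univalent near $\overline\DD$ and maps $\overline\DD$ into $\DD$. On $\overline\DD$ we have
\[
|\Phi_j'|\le3M_j,\qquad|\Phi_j(z)-z|\le Cj/N_j .
\]
The first bound follows from $|z\phi'/\phi|\le(1+|z|)/(1-|z|)$. The second holds because $u=\log(\phi_{M_j}/z)$ satisfies $\re u\le0$ and $|u|\le C\log M_j$. Consequently, for $n\ge j$,
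\[
\sup_{\overline\DD}|\Phi_j\circ\dots\circ\Phi_n-\Phi_j\circ\dots\circ\Phi_{n-1}|
\le2^{j-n}\,\frac{N_n}{N_j}\cdot\frac{Cn}{N_n}.
\]
So $H_j=\lim_n\Phi_j\circ\dots\circ\Phi_n$ exists uniformly on $\overline\DD$, and $|H_j(z)-z|\le Cj/N_j$.

Let $F=H_1$ and $F_n=\Phi_1\circ\dots\circ\Phi_n$. Then $F=F_{j-1}\circ H_j$, where $F_{j-1}$ is injective on $\overline\DD$. If $F(z)=F(z')$, then $H_j(z)=H_j(z')$ for all $j$, and so $z=z'$. Thus $F$ is conformal in $\DD$, and continuous and injective on $\overline\DD$.

By \eqref{eq:glue}, \eqref{eq:block} and induction,
\[
Q_{N_{n+1}}(L_{F_n})\ge\Sigma_*^2\log N_{n+1}-Cn .
\]
By \eqref{eq:low}, for $k<N_{n+1}$ the coefficient $\hat L_F(k)$ equals $\hat L_{F_n}(k)$ multiplied by $\prod_{j>n}\phi_{M_j}'(0)^{k/N_j}\ge e^{-Ck/N_{n+1}}$. In view of \eqref{eq:blocks}, the displayed bound holds for $L_F$ as well. Since $\log N_{n+1}\asymp n^2$ and $\log(N_{n+1}/N_n)\le Cn$, \eqref{eq:LV} shows that $f_*=F/F'(0)$ is extremal.
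\end{proof}

\section{Fractal approximation}\label{sec:fractal}

We now turn the building blocks $\phi_M$ into Julia sets by means of Faber polynomials. Functions on $\DD^*=\{|z|>1\}$ are regarded as functions of $1/z\in\DD$.

\begin{proof}[Proof of Theorem \ref{thm:julia}]
Let $d$ be large, $M=\lfloor d/\log^2d\rfloor$ and $\psi(z)=1/\phi_M(1/z)$. On $\{|z|>e^{-1/M}\}$, the map $\psi$ is univalent and $2\le|\psi(z)|\le1000|z|$. Put
\[
\Lambda(z)=\log\frac{z\psi'(z)}{\psi(z)}=L_{\phi_M}(1/z).
\]
Let $P$ be the polynomial part of $(\psi^{-1})^d$ at infinity. Its leading coefficient is positive.

\smallskip\noindent{\em Step 1.}
By Cauchy's formula, for $|z|\ge e^{-1/(3M)}$,
\[
P(\psi(z))-z^d=\frac1{2\pi i}\int_{|\xi|=e^{-2/(3M)}}\frac{\xi^d\,\psi'(\xi)}{\psi(\xi)-\psi(z)}\,d\xi .
\]
Koebe's theorem gives $|\psi(\xi)-\psi(z)|\ge c|\psi'(\xi)|/M$. Therefore
\[
P(\psi(z))=z^d(1+\varepsilon(z)),\qquad|\varepsilon|\le CMe^{-d/(3M)}\le d^{-10},\qquad\varepsilon(\infty)=0 .
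\]
By Cauchy's estimates, for $|z|\ge\rho:=e^{-1/(6M)}$,
\begin{equation}\label{eq:delta}
\frac{z\,(P\circ\psi)'(z)}{d\cdot P(\psi(z))}=e^{\delta(z)},\qquad|\delta|\le Cd^{-10},\qquad\delta(\infty)=0 .
\end{equation}

\smallskip\noindent{\em Step 2.}
The Jordan domain $D$ bounded by $\psi(\rho\,\TT)$ contains $2\DD$ and, by \eqref{eq:delta}, all finite critical points of $P$. Also $|P|\le2\rho^d<1$ on $\overline D$. Hence $D$ lies in the immediate basin of an attracting fixed point. It follows that $P$ is hyperbolic and its Julia set is a quasicircle, see \cite[Chapter VI]{CG}.

On and inside $\psi(\TT)$ we have $|P|<2$, so these points do not escape. If $|z|\ge R:=10^{4/d}$, then $|P(\psi(z))|\ge|z|^d/2$. Thus $P(\psi(z))=\psi(z')$ with $|z'|\ge|z|^d/2000\ge2|z|$, and $\psi(z)$ escapes. Let $\varphi$ be the Riemann map of $\DD^*$ onto the basin of infinity with $\varphi(\infty)=\infty$ and $\varphi'(\infty)>0$. Then $\theta=\psi^{-1}\circ\varphi$ is a univalent self-map of $\DD^*$, and $1\le|\theta(z)/z|\le R$ by the maximum principle. Since $\log(\theta/z)$ is real at infinity,
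\begin{equation}\label{eq:theta}
\|\log(\theta/z)\|_{H^2}\le C/d .
\end{equation}

\smallskip\noindent{\em Step 3.}
Put $\Lambda_\varphi=\log(z\varphi'/\varphi)$. Differentiating $P(\varphi(z))=\varphi(z^d)$ and using \eqref{eq:delta}, we find
\[
\Lambda_\varphi(z)-\Lambda_\varphi(z^d)=(\Lambda-\delta)(\theta(z))=:\chi(z)=\sum_{k\ge1}\chi_kz^{-k}.
\]
For $1\le k<d$, the coefficient of $z^{-kd^n}$ in $\Lambda_\varphi$ is therefore $\chi_k+\chi_{kd}+\dots+\chi_{kd^n}$.

The function $L_{\phi_M}$ is $CM$-Lipschitz on $\DD$, and $|1/\theta-1/z|\le|\log(\theta/z)|$. So \eqref{eq:theta} gives $\|\chi-\Lambda\|_{H^2}\le CM/d$. The Dirichlet integral of $\Lambda-\delta$ over $\DD^*$ is at most $CM$. As $\theta$ is univalent, the same is true for $\chi$, and $\sum_{k\ge d^i}|\chi_k|^2\le CM/d^i$. Consequently, for every $n\ge0$,
\[
\Bigl(\sum_{1\le k<d}|\chi_k+\dots+\chi_{kd^n}|^2\Bigr)^{1/2}\ge Q_M(L_{\phi_M})^{1/2}-C\sqrt{M/d}.
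\]
Since $Q_M(L_{\phi_M})\le C\log d$ and $\sqrt{M/d}\le1/\log d$, it follows from \eqref{eq:block} that $Q_{d^n}(\Lambda_\varphi)\ge n(\Sigma_*^2\log M-C)$.

The map $f(z)=\varphi'(\infty)/\varphi(1/z)$ belongs to $\bS$, and $L_f(z)=\Lambda_\varphi(1/z)$. By Lemma \ref{lem:negligible},
\[
\sigma^2(\log\varphi')=\sigma^2(\log f')\ge\frac{\Sigma_*^2\log M-C}{\log d}\ge\Sigma_*^2-C\,\frac{\log\log d}{\log d}.\qedhere
\]
\end{proof}

The image of the last map $f$ is a bounded quasidisk, so $f\in\bS_k$ for some $k<1$. Therefore
\begin{equation}\label{eq:klimit}
\lim_{k\to1}\Sigma^2(k)=\Sigma_*^2 .
\end{equation}

\section{Comparison with Brownian motion}\label{sec:brownian}

Let $Z_t$ be hyperbolic Brownian motion in $\DD$, started at $0$, with generator $\frac14(1-|z|^2)^2\Delta$ and filtration $\mathcal F_t$. It is a time change of planar Brownian motion, and its transition law is M\"obius invariant. As $t\to\infty$, it converges to a point $\zeta\in\TT$ with law $m$. By It\^o's formula, $\ell(Z_t)-t$ is a martingale with quadratic variation at most $2t$. We write $d_\DD$ for the hyperbolic distance. In almost sure statements, the implied constants may be random.

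Fix $f\in\bS$ and put $b=\log f'$. By the conformal invariance of Brownian motion \cite[Chapter V]{RY}, on a possibly enlarged probability space,
\[
b(Z_t)=\bW(T_t),\qquad T_t=\int_0^t(1-|Z_u|^2)^2\,|b'(Z_u)|^2\,du .
\]
The clock $T_t$ is $36$-Lipschitz. By rotation invariance, $\E\,T_t=\E|b(Z_t)|^2=\E\,V_b(\ell(Z_t))$. Applying this identity to $b\circ\gamma_a$ with $a=Z_t$, and using \eqref{eq:box} and $\E\,\ell(Z_u)=u$, we obtain
\begin{equation}\label{eq:cond}
\E\,[\,T_{t+u}-T_t\mid\mathcal F_t\,]\le\Sigma_*^2\,u+C .
\end{equation}

\subsection{An invariance principle}

\begin{lemma}\label{lem:clock}
Almost surely, $T_t\le\Sigma_*^2t+\mathcal O(t^{3/4})$. If $f$ is extremal, then almost surely $T_t=\Sigma_*^2t+\mathcal O(t^{3/4})$.
\end{lemma}

\begin{proof}
Put $D_t=\Sigma_*^2t-T_t$. For $R=2^j$, let $Y_R$ be the maximum of $D_k-D_{k'}$ over integers $0\le k\le k'\le R$. Divide $[k,k']$ into $\lceil R^{2/3}\rceil$ equal intervals. The increments of $T$ over these intervals are at most $36R^{1/3}$. By \eqref{eq:cond}, their conditional means add up to at most $\Sigma_*^2(k'-k)+CR^{2/3}$. Azuma's inequality and a union bound give
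\begin{equation}\label{eq:azuma}
\PP(Y_R>R^{7/10})\le CR^2\exp(-cR^{1/15}),
\end{equation}
uniformly in $f$. For integers $0\le k\le R$,
\[
-Y_R\le D_k\le D_R+Y_R .
\]
So the first assertion follows from the Borel--Cantelli lemma.

Since $Y_R\le36R$, \eqref{eq:azuma} also gives $\E\,Y_R\le CR^{7/10}$. If $f$ is extremal, then
\[
\E\,D_R=\E\bigl[\Sigma_*^2\,\ell(Z_R)-V_b(\ell(Z_R))\bigr]\le C\,\E\sqrt{\ell(Z_R)}\le C\sqrt R .
\]
As $D_R+Y_R\ge0$, Markov's inequality yields $\PP(D_R+Y_R>R^{3/4})\le CR^{-1/20}$. This is summable over $R=2^j$, which proves the second assertion.
\end{proof}

\begin{lemma}\label{lem:track}
Almost surely, $\ell(Z_t)=t+\mathcal O(t^{3/5})$ and $d_\DD(Z_t,|Z_t|\zeta)=\mathcal O(\log t)$.
\end{lemma}

\begin{proof}
The first estimate follows from the bound on the quadratic variation. Given $Z_k$, the law of $\zeta$ is the Poisson kernel. Hence $|\zeta-Z_k|>k^2(1-|Z_k|)$ has probability at most $Ck^{-2}$, and the second estimate holds at integer times. The variable $\max_{k\le t\le k+1}d_\DD(Z_t,Z_k)$ has the same law as $\max_{t\le1}d_\DD(Z_t,0)\le\max_{t\le1}\ell(Z_t)+\log4$, which has Gaussian tails. It is therefore $\mathcal O(\log k)$ almost surely.
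\end{proof}

We shall use a standard consequence of the reflection principle and the Borel--Cantelli lemma: almost surely, for every $K$,
\begin{equation}\label{eq:modulus}
\max\bigl\{|\bW(u)-\bW(v)|:\ u,v\le Ks,\ |u-v|\le Ks^{3/4}\bigr\}=o(s^{2/5}).
\end{equation}
Let $t(s)$ be the first time at which $\ell(Z_t)=s$, and put $\vartheta_s=T_{t(s)}$.

\begin{theorem}\label{thm:invariance}
For every $f\in\bS$, almost surely,
\[
\log f'(r_s\zeta)=\bW(\vartheta_s)+\mathcal O(\log s),\qquad\vartheta_s\le\Sigma_*^2s+\mathcal O(s^{3/4}).
\]
If $f$ is extremal, then almost surely $\log f'(r_s\zeta)=\bW(\Sigma_*^2s)+o(s^{2/5})$.
\end{theorem}

\begin{proof}
By Lemma \ref{lem:track}, $t(s)=s+\mathcal O(s^{3/5})$ and $d_\DD(Z_{t(s)},r_s\zeta)=\mathcal O(\log s)$. The function $b$ is Lipschitz in the hyperbolic metric. It remains to apply Lemma \ref{lem:clock} and \eqref{eq:modulus}.
\end{proof}

\subsection{Equality of the universal constants}

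\begin{proof}[Proof of Theorem \ref{thm:principle}]
Almost surely, $\limsup_{t\to\infty}|\bW(t)|/\sqrt{t\log\log t}=1$. By Theorem \ref{thm:invariance}, $C_{\LIL}(f)\le\Sigma_*$ for all $f\in\bS$, with equality for $f_*$. In view of \eqref{eq:ivrii}, \eqref{eq:klimit} and $B\ge B_k$, it only remains to bound $B(\tau)$ from above.

Fix $t>0$ and let $\xi=b(Z_{(n+1)t})-b(Z_{nt})$. Conditionally on $\mathcal F_{nt}$, we have $\E\,\xi=\E\,\xi^2=0$ and $\E|\xi|^2\le\Sigma_*^2t+C$. Moreover, $\xi$ has Gaussian tails with constants depending only on $t$. Expanding the exponential and iterating, we get
\[
\E\,|e^{\tau b(Z_{nt})}|\le\Bigl(1+\tfrac14|\tau|^2(\Sigma_*^2t+C)+C_t|\tau|^3\Bigr)^n,\qquad|\tau|\le1 .
\]
The law of $Z_{nt}$ is rotation invariant, and $\ell(Z_{nt})/n\to t$ in probability. Since the circular means of $|e^{\tau b}|$ increase with the radius,
\[
\beta_f(\tau)\le\tfrac14|\tau|^2\bigl(\Sigma_*^2+C/t\bigr)+C_t|\tau|^3/t .
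\]
The constants do not depend on $f$. We let $\tau\to0$ and then $t\to\infty$.
\end{proof}

\section{Hausdorff measures}\label{sec:hausdorff}

\subsection{An integral test}
The Kolmogorov--Petrovskii--Erd\H os test \cite{E} is usually stated for barriers $g$ such that $g(s)/\sqrt s$ increases. To treat all gauges we need the following version, which we prove by the classical second moment method.

\begin{lemma}\label{lem:test}
Let $W$ be a standard real Brownian motion. Given any function $G\colon[1,\infty)\to[0,\infty)$, put $g(s)=\inf_{s'\ge s}G(s')$ and
\[
J=\int_1^\infty\Bigl(1+\frac{g(s)}{\sqrt s}\Bigr)e^{-g(s)^2/(2s)}\,\frac{ds}s .
\]

{\em (i)} If $J<\infty$, then almost surely $\max_{u\le s}W_u\le g(s)-s^{2/5}$ for all large $s$.

{\em (ii)} If $J=\infty$, there is a countable set $\mathcal T$ such that almost surely $W_s\ge G(s)+s^{2/5}$ for arbitrarily large $s\in\mathcal T$.
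\end{lemma}

\begin{proof}
For $n\ge1$, let $p_n=n^{-1/2}e^{-n/2}$ and $E_n=\{x\ge0:g(e^x)^2\le ne^x\}$. Since $(1+y)e^{-y^2/2}\asymp\sum_{n\ge y^2}np_n$ for $y\ge0$, we have $J\asymp\sum_nnp_n|E_n|$.

Call a pair of integers $(n,j)$ \emph{marked} if $[j/n,(j+1)/n)$ meets $E_n$, and let $\nu_n$ be the number of marked pairs with first entry $n$. If $(n,j)$ is marked and $j\ge1$, then $[(j-1)/n,j/n)\subset E_{n+7}$, because $g$ is non-decreasing and $ne^{2/n}\le n+7$. Thus $n|E_n|\le\nu_n\le1+n|E_{n+7}|$, and
\begin{equation}\label{eq:marked}
J<\infty\quad\Longleftrightarrow\quad\sum_{(n,j)\text{ marked}}p_n<\infty .
\end{equation}

(i) Suppose that $\max_{u\le s}W_u>g(s)-s^{2/5}$ for a large $s$, and let $n=\lfloor g(s)^2/s\rfloor+1$. By the law of the iterated logarithm, $n\le\log s$. Choose $j$ with $\log s\in[j/n,(j+1)/n)$ and put $s_+=e^{(j+1)/n}$. Then $(n,j)$ is marked. As $g(s)-s^{2/5}\ge\sqrt s\,(\sqrt n-2/\sqrt n)$ and $s\le s_+\le e^{1/n}s$, we get
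\[
\max_{u\le s_+}W_u\ge\sqrt{s_+}\,\bigl(\sqrt n-3/\sqrt n\bigr).
\]
For a fixed pair $(n,j)$, this event has probability at most $Cp_n$. By \eqref{eq:marked}, it occurs for only finitely many marked pairs, which proves (i).

(ii) For each marked pair $\alpha=(n,j)$, choose $x_\alpha\in E_n\cap[j/n,(j+1)/n)$ and put $s_\alpha=e^{x_\alpha}$. Choose also $t_\alpha\ge s_\alpha$ with $G(t_\alpha)\le g(s_\alpha)+1$, and let $\mathcal T=\{t_\alpha\}$. The events
\[
A_\alpha=\bigl\{W_{s_\alpha}/\sqrt{s_\alpha}>\sqrt{n+1}\,\bigr\}
\]
satisfy $\PP(A_\alpha)\asymp p_n$.

Consider marked pairs $\alpha=(n,j)$ and $\alpha'=(n',j')$ with $n\le n'$. The two standard Gaussians involved have correlation $\rho=e^{-|x_\alpha-x_{\alpha'}|/2}$. If $\rho\le1/(n'+1)$, their joint density is at most $C\exp\bigl(-\frac{u^2+v^2}{2(1+\rho)}\bigr)$, and so
\begin{equation}\label{eq:far}
\PP(A_\alpha\cap A_{\alpha'})\le Cp_np_{n'} .
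\end{equation}
If $\rho>1/(n'+1)$, we use the tail of their sum, together with
\[
\frac{(\sqrt{n+1}+\sqrt{n'+1})^2}{4(1+\rho)}\ge\frac n2+\frac{n'-n}8+\frac{n'(1-\rho)}{16},
\]
to obtain
\begin{equation}\label{eq:near}
\PP(A_\alpha\cap A_{\alpha'})\le Cp_n\,e^{-(n'-n)/8}\,e^{-n'(1-\rho)/16}.
\end{equation}
In this case $|x_\alpha-x_{\alpha'}|\le2\log(n'+1)$ and $1-\rho\ge c\min(|x_\alpha-x_{\alpha'}|,1)$. For fixed $\alpha$ and $n'$, the sum of the last factor over these $j'$ is at most $C+Cn'\log(n'+1)e^{-cn'}\le C$. So the terms \eqref{eq:near} with $\alpha$ fixed add up to at most $Cp_n$.

Fix a large $R$. The marked pairs with $s_\alpha<\max(R,e^n)$ make a finite contribution to the sum in \eqref{eq:marked}. Among the others, select a finite family with $1\le\sum\PP(A_\alpha)\le2$. By \eqref{eq:far} and \eqref{eq:near}, the number of selected events which occur has second moment at most $C$. Hence one of them occurs with probability at least $c$. On a selected event $A_\alpha$,
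\[
W_{s_\alpha}\ge g(s_\alpha)+\frac{\sqrt{s_\alpha}}{3\sqrt{\log s_\alpha}}\ge G(t_\alpha)+s_\alpha^{2/5}.
\]
Order the family by the times $s_\alpha$, and condition on $A_\alpha$ being the first event to occur. By independence of increments, with conditional probability at least $\PP(W_1\ge1)$,
\[
W_{t_\alpha}-W_{s_\alpha}\ge\sqrt{t_\alpha-s_\alpha}\ge t_\alpha^{2/5}-s_\alpha^{2/5}.
\]
Thus the inequality in (ii) holds for some $s\in\mathcal T\cap[R,\infty)$ with probability bounded below independently of $R$. The event in (ii) therefore has positive probability. It is a tail event for $W$, so its probability is one.
\end{proof}

\subsection{Stopping arcs}
We pass from the growth of $f'$ to Hausdorff measures by a covering argument in the spirit of \cite{M85}. Let $f\in\bS$. The harmonic measure of $f(\DD)$ at $0$ is the image of $m$ under the radial limits $f(\zeta)$.

For a dyadic arc $I\subset\TT$ with $m(I)=2^{-n}$ and midpoint $\zeta_I$, put
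\[
z_I=(1-2^{-n})\zeta_I,\qquad\delta_I=m(I)\,|f'(z_I)| .
\]
By Koebe's theorems, the values of $\delta_I$ for an arc and its parent are comparable, and
\begin{equation}\label{eq:disjoint}
\text{the disks }\{|w-f(z_I)|<c\,\delta_I\}\text{ are pairwise disjoint.}
\end{equation}
Prawitz's inequality \cite[Theorem 2.22]{D} gives $\int_{\TT}|F|^{1/4}dm\le C$ for all $F\in\bS$. We apply it to the normalisation of $f\circ\gamma_{z_I}$. The Poisson kernel at $z_I$ is at least $c/m(I)$ on $I$, so
\begin{equation}\label{eq:prawitz}
m\{\zeta\in I:|f(\zeta)-f(z_I)|>n^5\delta_I\}\le Cn^{-5/4}m(I),\qquad n\ge1 .
\end{equation}
The right sides have a finite sum over all such arcs.

Let $I(\zeta,s)$ be the largest dyadic arc containing $\zeta$ with $\delta_I\le e^{-s}$. If $\zeta\in I$ and $m(I)=2^{-n}$, then $d_\DD(z_I,r_{n\log2}\,\zeta)\le C$. By Theorem \ref{thm:invariance}, for almost every $\zeta$ we have $\log(1/\delta_I)=n\log2+\mathcal O(n^{3/5})$ along the arcs containing $\zeta$. So $I=I(\zeta,s)$ exists, and its generation satisfies $n\log2=s+\mathcal O(s^{3/5})$. By \eqref{eq:prawitz} and the Borel--Cantelli lemma, for almost every $\zeta$ and all large $s$,
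\begin{equation}\label{eq:good}
ce^{-s}\le\delta_I\le e^{-s},\qquad|f(\zeta)-f(z_I)|\le(2s)^5e^{-s}.
\end{equation}

Put $X_s=\log\bigl(e^s\,m(I(\zeta,s))\bigr)=-\log|f'(z_{I(\zeta,s)})|+\mathcal O(1)$. Let $\kappa=\Sigma_*/\sqrt2$, and define a standard Brownian motion by $\kappa W_s=-\re\bW(\Sigma_*^2s)$. Theorem \ref{thm:invariance} and \eqref{eq:modulus} show that almost surely
\begin{align}
X_s&\le\kappa\max_{u\le s}W_u+o(s^{2/5})&&\text{for any }f\in\bS,\label{eq:Xupper}\\
X_s&=\kappa W_s+o(s^{2/5})&&\text{for extremal }f.\label{eq:Xequal}
\end{align}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Similarities preserve the null sets of $\HH^h$, so it suffices to consider domains $f(\DD)$ with $f\in\bS$. We apply Lemma \ref{lem:test} to
\[
G(s)=\kappa^{-1}\log^+\bigl(e^sh(e^{-s})\bigr).
\]
The integral in the lemma is then finite if and only if $J(h)$ is finite.

(i) Lemma \ref{lem:test}(i) shows in particular that $G(s)>0$ for large $s$. Together with \eqref{eq:Xupper}, it gives for almost every $\zeta$ and all large $s$
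\begin{equation}\label{eq:light}
m(I(\zeta,s))\le h(e^{-s})\exp(-\kappa s^{2/5}/2).
\end{equation}
Let $E(s_0)$ be the set where \eqref{eq:good} and \eqref{eq:light} hold for all $s\ge s_0$. These sets increase to a set of full measure.

Suppose $A\subset\C$ has diameter at most $e^{-s}$, where $s\ge s_0$. For $\zeta\in E(s_0)\cap f^{-1}(A)$, the points $f(z_{I(\zeta,s)})$ lie in a disk of radius $Cs^5e^{-s}$. By \eqref{eq:disjoint} and \eqref{eq:good}, at most $Cs^{10}$ different arcs $I(\zeta,s)$ occur. For large $s$, \eqref{eq:light} now shows that $E(s_0)\cap f^{-1}(A)$ has outer measure at most $h(e^{-s})$. Hence this outer measure is at most $h(\diam A)$ for all sufficiently small sets $A$. Summing over coverings, we see that the preimage of an $\HH^h$-null set meets each $E(s_0)$ in a null set. Thus $\omega\ll\HH^h$.

(ii) Let $f=f_*$ be the map from Proposition \ref{prop:jordan}. By Lemma \ref{lem:test}(ii) and \eqref{eq:Xequal}, for almost every $\zeta$ there are arbitrarily large $s$ with
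\begin{equation}\label{eq:heavy}
m(I(\zeta,s))\ge h(e^{-s})\exp(\kappa s^{2/5}/2).
\end{equation}
Let $E(s_0)$ now be the set of these $\zeta$ for which \eqref{eq:good} holds for all $s\ge s_0$.

Given $R\ge s_0$, consider the arcs $I=I(\zeta,s_I)$ which satisfy \eqref{eq:heavy} for some $s_I\ge R$. The maximal ones are disjoint and cover $E(s_0)$. For each of them, $I=I(\zeta',s_I)$ for all $\zeta'\in I$. So by \eqref{eq:good}, $f(I\cap E(s_0))$ can be covered by $Cs_I^{10}$ sets of diameter $e^{-s_I}\le e^{-R}$. Summing over the maximal arcs,
\[
\sum_Is_I^{10}\,h(e^{-s_I})\le\sup_{s\ge R}s^{10}\exp(-\kappa s^{2/5}/2)\sum_Im(I)\longrightarrow0,\qquad R\to\infty .
\]
Hence $\HH^h(f(E(s_0)))=0$. The union of these sets over integers $s_0$ is contained in a Borel set of zero $\HH^h$-measure, and this set has full harmonic measure.
\end{proof}

\section{Limit distributions}\label{sec:limit}

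Theorem \ref{thm:invariance} says that the clock of a conformal map runs asymptotically no faster than that of $f_*$. We now show that the clock of $f_*$ can be stopped by passing to a subdomain.

\begin{proof}[Proof of Theorem \ref{thm:limit}]
Let $v=\sup_{T\le\Sigma_*^2}\E\,\Psi(\bW(T))$. We first recall how this stopping problem is discretised. Put $t_j=j\Sigma_*^2/n$ for $1\le j\le n-1$. Restricting $T$ to these times changes the supremum by $\mathcal O(n^{-1/2})$, since $\Psi$ is Lipschitz. The restricted problem has the continuous value functions
\[
u_{n-1}=\Psi,\qquad u_j(w)=\max\bigl\{\Psi(w),\ \E\,u_{j+1}(w+\bW(t_1))\bigr\}.
\]
In particular, $v$ is the same for every filtration in which $\bW$ is a Brownian motion.

Let $O_j=\{u_j-\Psi<\eta\}$, with $\eta>0$ chosen so that each $\partial O_j$ has zero area. Note that $O_{n-1}=\C$. Let $T^*$ be the first $t_j$ with $\bW(t_j)\in O_j$. Given $\varepsilon>0$, we have $\E\,\Psi(\bW(T^*))\ge v-\varepsilon$ if $n$ is large and $\eta$ is small.

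\smallskip\noindent{\em Step 1: the upper bound.}
The point $Z_{t(s)}$ is uniform on $\{|z|=r_s\}$. So $\log f'(r_s\zeta)$ has the same law as $\bW(\vartheta_s)$, and $\vartheta_s$ is a stopping time for the time-changed filtration. By Lemma \ref{lem:track} and \eqref{eq:azuma}, $\PP(\vartheta_s>(\Sigma_*^2+\varepsilon)s)\to0$ uniformly in $f$. Replacing $\vartheta_s$ by $\min(\vartheta_s,\Sigma_*^2s)$ and rescaling, we get
\[
\sup_{f\in\bS}\E\,\Psi\bigl(\bW(\vartheta_s)/\sqrt s\,\bigr)\le v+C\sqrt\varepsilon+o(1).
\]

\smallskip\noindent{\em Step 2: a stopped domain.}
Let $b=\log f_*'$, let $s$ be large, and put $k_j=\lfloor js/(n\log2)\rfloor$. Call a dyadic arc $I$ of generation $k_j$ \emph{stopped} if $b(z_I)/\sqrt s\in O_j$. For every stopped arc, remove from $\DD$ the box $\{r\zeta':\zeta'\in\overline I,\ r\ge|z_I|\}$. What remains is a starlike Jordan domain $D$ whose boundary has length at most $C$, and
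\[
\tfrac12\DD\subset D\subset\{1-|z|>e^{-s+s/n}\}.
\]

Let $Z^D$ be the point at which $Z$ exits $D$. We claim that $b(Z^D)/\sqrt s$ converges in law to $\bW(T^*)$. By Theorem \ref{thm:invariance}, the variables $w_j=b(r_{js/n}\zeta)/\sqrt s$ converge jointly in law to the variables $\bW(t_j)$. Suppose that, no later than its exit from $D$, the path visits the box over an arc $I$ of generation $k_j$. By Lemma \ref{lem:track}, $|z_I-\zeta|\le s^{\mathcal O(1)}m(I)$. So $d_\DD(z_I,r_{js/n}\zeta)=\mathcal O(\log s)$ and $b(z_I)/\sqrt s=w_j+o(1)$.

As $\partial O_j$ has zero area, with probability tending to one, each such arc is stopped if and only if $w_j\in O_j$. On this event the path exits $D$ upon reaching $\{|z|=1-2^{-k_j}\}$, where $j$ is the first index with $w_j\in O_j$. Then $b(Z^D)/\sqrt s=w_j+o(1)$, and the claim follows.

\smallskip\noindent{\em Step 3: the lower bound.}
Let $\psi\colon\DD\to D$ be the Riemann map with $\psi(0)=0$ and $\psi'(0)\in[\frac12,1]$. Put $f=f_*\circ\psi/\psi'(0)\in\bS$. The length bound gives $\|\psi'\|_{H^1}\le C$, so $\log|\psi'|$ has bounded $L^1$-means. By Kolmogorov's weak type inequality for conjugate functions, $\log\psi'(r_s\zeta)$ is bounded in probability. Moreover,
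\[
\int_{\TT}|\psi(\zeta)-\psi(r_s\zeta)|\,dm\le Ce^{-s},
\]
while $b$ is $Ce^{s-s/n}$-Lipschitz on $\overline D$. Hence $\log f'(r_s\zeta)-b(\psi(\zeta))$ is bounded in probability. Since $\psi(\zeta)$ has the same law as $Z^D$, Step 2 gives
\[
\int_{\TT}\Psi\bigl(\log f'(r_s\zeta)/\sqrt s\,\bigr)\,dm\longrightarrow\E\,\Psi(\bW(T^*))\ge v-\varepsilon .
\]
This proves the first assertion.

For the second, approximate the indicator of $\{\re w>x\}$ from above and below by Lipschitz functions of $\re w$. The limit is $\PP\bigl(\max_{t\le\Sigma_*^2}\re\bW(t)>x\bigr)$, which the reflection principle evaluates as stated.
\end{proof}

\end{document}
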